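\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{mainA}{Theorem~\ref{main}}
\newtheorem*{mainB}{Theorem~\ref{dichotomy}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Comment}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ins}{\trianglelefteq}
\newcommand{\pins}{\vartriangleleft}
\newcommand{\res}{{\restriction}}
\newcommand{\ZF}{\textup{ZF}}
\newcommand{\ZFC}{\textup{ZFC}}
\newcommand{\DC}{\textup{DC}}
\newcommand{\AD}{\textup{AD}}
\newcommand{\AC}{\textup{AC}}
\newcommand{\HC}{\textup{HC}}
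\newcommand{\Col}{\textup{Col}}
\newcommand{\Hull}{\textup{Hull}}
\newcommand{\crit}{\textup{crit}}
\newcommand{\lh}{\textup{lh}}

\begin{document}

\title[The reals of a mouse in $L(\R)$]{Wellordering the reals of a mouse in $L(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Steel's conjecture that the reals of an $\omega$-small mouse $\M$ have a wellorder in $L(\R\cap\M)$. In fact, $L(\R\cap\M)=L[\M|\omega_1^\M]$. Steel's companion conjecture on inner model operators follows. We also conclude that, for an arbitrary mouse $\M$, the model $L(\R\cap\M)$ satisfies either the axiom of choice or the axiom of determinacy.
\end{abstract}

\maketitle

\section{Introduction}

The analysis of scales in $L(\R)$ and $K(\R)$, due to Steel \cite{SLR,SKR} and Cunningham \cite{C2,C3}, describes the levels of a hierarchy built over the reals for as long as they satisfy determinacy. The same hierarchies can be built over the reals of a mouse. Determinacy may then fail at some level, and one wants to know what takes its place.

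\begin{question}[Q] Given a mouse $\M$, must $L(\R\cap\M)$ satisfy either $\AD$ or $\AC$?
\end{question}

The difficult mice are the $\omega$-small ones, that is, those with no extender above infinitely many Woodin cardinals. Steel conjectured in \cite{TWMS} that the reals of such a mouse always have a wellorder in $L(\R\cap\M)$; see also \cite[Conjecture 1.9]{Gaps}. We prove this conjecture in section~\ref{final}.

\begin{mainA}[$\ZF+\DC$] Let $\M$ be an $\omega$-small mouse, possibly over a real. Put $\sigma=\R\cap\M$ and $\m=\M|\omega_1^\M$. Then $L(\sigma)=L[\m]$. Moreover, $\m\in L(\sigma)^Z$ for every transitive model $Z$ of $\ZFC^-$ with $\m\in Z$.
\end{mainA}

No closure of $\M$ is assumed. When $\M$ has no uncountable cardinal, $\m$ is $\M$ itself. The theorem implies Steel's conjecture on inner model operators (Corollary~\ref{operators}), and it leads to a full answer to Question (Q).

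\begin{mainB}[$\ZFC$] Let $\M$ be any mouse and $\sigma=\R\cap\M$. Either $L(\sigma)=L[\M|\omega_1^\M]$, and so $L(\sigma)\models\AC$, or $L(\sigma)\models\AD$ and $L(\sigma)$ embeds elementarily into $L(\R)$.
\end{mainB}

Earlier work on Steel's conjecture divides into cases, according to the kind of $\Sigma_1$-gap of $L(\R)$ at which the closure of $\M$ gives out. Rudominer and Steel proved some instances (see \cite{Rud} and \cite[\S1.4]{Gaps}). Schlutzenberg and Steel \cite{Gaps} proved key lemmas toward the cases in which $\omega_1^\M$ exists and the gap is weak, strong, or the successor of such a gap. They state those cases as an expected theorem. Related results at gaps of countable cofinality are in \cite{Ladder}. That line of work aims at the finer Rudominer--Steel conjecture, which says that the level of $L(\sigma)$ over which a wellorder is first definable embeds into a level of $L(\R)$. We do not prove this finer conjecture.

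The closest general result is the following theorem of Schlutzenberg \cite[Theorem 1.1]{OD}, which builds on Schindler and Steel \cite{SILE}.

\begin{theorem}\label{old} If $\M$ is a tame mouse in which $\omega_1$ exists, then $\M|\omega_1^\M$ is definable over $(H_{\omega_2})^\M$ from a real.
\end{theorem}

This definition quantifies over subsets of $\omega_1^\M$, so it does not place a wellorder in $L(\sigma)$.

We use two known methods. One is the weak iteration game, which comes from Martin and Steel \cite{MS} and is applied to $\omega$-small mice in \cite[\S7]{Outline}. The other is the computation of Q-structures by genericity iterations and P-constructions, from \cite{SILE}; it is combined with comparison in \cite{OD}. The new steps are to apply Shoenfield absoluteness to the weak iteration game restricted to $\m$, and to show that an iteration which runs through all of $\m$ lets $L(\sigma)$ reconstruct $\m$. No division into types of gaps is needed. In sections~\ref{pairs}--\ref{final} we
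\begin{itemize}
\item define Q-pairs and state the standard facts we use,
\item describe the plan of the proof,
\item introduce the restricted iteration game,
\item set up comparison together with genericity iteration,
\item analyze $\m$ under the assumption that it is not in $L(\sigma)$,
\item prove the two theorems above.
\end{itemize}

\subsection*{Preliminaries and notation}
We work in $\ZF+\DC$. The theory $\ZFC^-$ is $\ZFC$ without the power set axiom, formulated with collection. Premice are Mitchell--Steel premice \cite{FSIT,Outline} over a fixed real, which we suppress. A \emph{mouse} is a countable $(0,\omega_1+1)$-iterable premouse.

We write $o(R)$ for the ordinal height of $R$, $R|\gamma$ for its level of height $\gamma$, and $R\|\gamma$ for that level without its top extender. The next level above $R$ in the $J$-hierarchy is $J(R)$. Two premice are \emph{comparable} if one is an initial segment ($\ins$) of the other. A proper level $N$ is \emph{projecting} if $\rho_\omega(N)=\omega$. An extender $E$ has index $\lh(E)$ and natural length $\nu(E)$. We say that $R$ has an extender \emph{above} $\gamma$ if some extender of $R$, possibly the top one, has index greater than $\gamma$.

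Woodinness is always understood to be witnessed by extenders on the sequence. A premouse $R$ is \emph{$\omega$-small} if $R|\crit(E)$ has only finitely many Woodin cardinals, for every extender $E$ of $R$. In that case every Woodin cardinal $\zeta$ of $R$ is a strong cutpoint: each extender above $\zeta$ has critical point greater than $\zeta$.

\section{Q-pairs}\label{pairs}

\begin{definition} A \emph{Q-pair} is a pair $(R,\zeta)$, where $R$ is a countable $\omega$-small premouse and one of the following holds:
\begin{enumerate}
\item $\zeta=\omega$, and $R$ is sound and projects to $\omega$;
\item $\zeta<o(R)$ is Woodin in $R$, and $R$ is sound over $R|\zeta$ and projects to an ordinal $\le\zeta$;
\item $\zeta=o(R)$ and $R$ is passive.
\end{enumerate}
The \emph{base} of the pair is $R|\zeta$. Its \emph{degree} is the $k$ with $\rho_{k+1}(R)\le\zeta<\rho_k(R)$, or $0$ in case (3). The pair is \emph{iterable} if $R$ is $(k,\omega_1+1)$-iterable above $\zeta$. It is \emph{terminal} if $\zeta>\omega$ and $J(R)$ is a premouse in which $\zeta$ is not Woodin.
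\end{definition}

Note that if $(R,\zeta)$ is terminal and $(R',\zeta)$ is a Q-pair, then $R$ is not a proper initial segment of $R'$.

A \emph{tree on} a Q-pair $(R,\zeta)$ of degree $k$ is a $k$-maximal iteration tree $\T$ on $R$ above $\zeta$, possibly padded. Thus $\T$ has models $M_\alpha$ and strictly increasing indices $\ell_\alpha>\zeta$, and $E_\alpha$ is the top extender of $M_\alpha|\ell_\alpha$. If this level is passive, then $M_{\alpha+1}=M_\alpha$. We require that $\ell_\alpha$ be a cardinal of $M_\beta\|\ell_\beta$ for $\alpha<\beta$. A \emph{putative} tree may have an illfounded last model.

When $\T$ has limit length, let $\delta(\T)=\sup_\alpha\ell_\alpha$ and $M(\T)=\bigcup_\alpha M_\alpha\|\ell_\alpha$. For a cofinal wellfounded branch $b$, let $Q(b,\T)$ be the longest initial segment of $M_b$ in which $\delta(\T)$ is Woodin, or $M(\T)$ if there is no such segment. Then $(Q(b,\T),\delta(\T))$ is a Q-pair, and it is terminal when $Q(b,\T)\ne M_b$. We use the same notation for other normal trees.

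We now list the known results that we need.

\begin{fact}[\cite{Stacks}]\label{stacks} Every projecting level $N$ of a mouse is $(\omega,\omega_1,\omega_1+1)^*$-iterable. That is, $N$ has a strategy $\Gamma$ for stacks of normal trees, where each round may begin with a drop in model or degree and may last up to $\omega_1+1$ steps. An $\omega$-sequence of countable rounds played by $\Gamma$ has only finitely many drops and has a wellfounded direct limit.
\end{fact}

\begin{fact}[{\cite[\S\S3,4]{Outline}}]\label{compare} Iterable Q-pairs with the same base are comparable. If $(R,\zeta)$ and $(P,\delta)$ are Q-pairs of degree $k$, $(P,\delta)$ is iterable, and some near $k$-embedding $R\to P$ sends $\zeta$ to $\delta$, then $(R,\zeta)$ is iterable.
\end{fact}

\begin{fact}[{\cite[\S3]{Outline}}]\label{cores} Let $\T$ be a tree on $(R,\zeta)$ that uses an extender before stage $\alpha$. Then $M_\alpha$ is unsound over $R|\zeta$. Let $C$ be its core over $R|\zeta$, taken at the first degree at which soundness fails. There is an $\varepsilon<\alpha$ such that $E_\varepsilon\neq\emptyset$, $M_\varepsilon|\ell_\varepsilon\ins C\ins M_\varepsilon$, and $C$ projects strictly below $\nu(E_\varepsilon)$.

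If $(R,\zeta)$ has degree $k$ and $S$ is obtained from $R$ by a stack of trees above $\zeta$ with no drop in model or degree, then $\rho_{k+1}(S)\le\zeta<\rho_k(S)$ and $R$ is the $(k+1)$-core of $S$ over $R|\zeta$.
\end{fact}

In the first part, $C$ is the model reached at the last drop on the branch to $\alpha$, or $R$ if there is no drop. Neither part needs iterability.

\begin{fact}[{\cite[\S6]{Outline}; see also \cite[Lemma 2.1]{OD}}]\label{branches} Let $\T$ be a tree of limit length on a Q-pair. Distinct cofinal wellfounded branches $b,c$ have incomparable $Q(b,\T)$ and $Q(c,\T)$, and $b\in L[\T,Q(b,\T)]$. The same holds for any normal tree, for branches $b$ with $Q(b,\T)\ne M_b$.
\end{fact}

The next fact is proved by iterating a measure out of the universe.

\begin{fact}\label{sharps} Let $S\pins P$, with $P$ iterable above $o(S)$. Suppose that $P$ has an extender above $o(S)$, and that the first one has critical point greater than $o(S)$. Then every subset of $S$ in $L[S]$ belongs to $P$.
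\end{fact}

We use Woodin's extender algebra, with propositional variables $v_{\xi,n}$ for ordinals $\xi$ and $n\in\omega$. A set $a$ of such pairs is regarded as a truth assignment, and $a\res\eta=a\cap(\eta\times\omega)$. Fix a passive premouse $K$ and an ordinal $\mu$. Let $E$ be an extender of $K$ such that $\kappa=\crit(E)>\mu$ and $\nu(E)$ is a cardinal of $K$. Then $E$ induces the axioms
\[ i_E(\vec\varphi)_j\rightarrow\bigvee_{i<\kappa}\varphi_i, \]
where $\vec\varphi\in K|\lh(E)$ is a $\kappa$-sequence of infinitary formulas from $K|\kappa$, $j<\nu(E)$, and $i_E(\vec\varphi)_j\in K|\nu(E)$. Such an $E$ is an \emph{offender} in $K$ if $a$ falsifies one of its axioms. This depends on $a$ only through $a\res\nu(E)$.

\begin{fact}[Woodin; {\cite[\S7.2]{Outline}}]\label{algebra} Let $\mu<\delta=o(K)$, and suppose $K$ has no offenders. Let $Q$ be $L[K]$ or a premouse extending $K$, with $\delta$ Woodin in $Q$. Then the extender algebra of $K$ is $\delta$-c.c.\ in $Q$, and $a\res\delta$ determines a $Q$-generic filter on it. In particular $\delta$ remains regular in the extension.
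\end{fact}

\begin{fact}[P-constructions; {\cite[\S1]{SILE}}]\label{Pcon} Let $N$ be a projecting level of an $\omega$-small mouse, with $\delta=\omega_1^N<o(N)$. Let $K$ be an $\omega$-small premouse of height $\delta$, with finitely many Woodin cardinals, that is definable from parameters over $N|\delta$. Suppose that $\delta$ is Woodin in $J(K)$, that $G$ is generic over $J(K)$ for the extender algebra, and that $J(K)[G]$ and $J(N|\delta)$ have the same universe.

Build models $P_\gamma$ of height $\gamma$ above $P_\delta=K$, adding at each active level of $N$ the restriction of its extender. Continue as long as $\gamma\le o(N)$ and $P_\gamma$ is a premouse in which $\delta$ is Woodin. Let $P$ be the last model. Then:
\begin{enumerate}
\item For $\delta<\gamma\le o(P)$, the universe of $N|\gamma$ is $P_\gamma[G]$, and its extenders above $\delta$ are the canonical extensions of those of $P_\gamma$.
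\item $(P,\delta)$ is an iterable Q-pair.
\end{enumerate}
\end{fact}

We call this the \emph{P-construction of $N$ over $K$}. By (1), $N|\gamma$ can be recovered from $P_\gamma$, $N|\delta$ and $G$.

\section{The idea behind the proof of Theorem~\ref{main}}

Let $H$ be the universe of $\m$. We would like $L(\sigma)$ to recognize the projecting levels of $\m$ as the premice in $H$ that are iterable for trees in $H$. For $\omega$-small premice this is expressed by a game of length $\omega$ with moves in $H$ and a $\Pi^1_1$ payoff. Once $H$ is made countable, the existence of a winning strategy is a $\Sigma^1_2$ statement. So $L(\sigma)$ knows which premice pass the test.

There are two obstacles. A true level might fail the test, because the correct branch of a tree in $H$ lies outside $H$. A false level might pass it, because its comparison with a true level does not stop within $H$. In both cases we obtain an iteration that makes $\m$ generic and runs through all of $\m$.

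Such an iteration carries a great deal of information. At each point where $\m$ is about to add an extender, the next projecting level of $\m$ is constructible from the earlier ones together with the current Q-structure. If $L(\sigma)$ recognizes these Q-structures, it can therefore rebuild $\m$. The Q-structures are proper initial segments of iterates, and a stack of trees drops only finitely often, so we may assume inductively that they are recognized. Thus each obstacle, if it occurs, itself puts $\m$ into $L(\sigma)$.

\section{Iteration games over a countable set}\label{games}

In this section $\sigma$ is a countable set of reals, closed under joins, with $\R\cap L[y]\subseteq\sigma$ for all $y\in\sigma$. Let $H=\bigcup_{y\in\sigma}\HC^{L[y]}$, and let $Z$ be a transitive model of $\ZFC^-$ with $H\in Z$. Since $H$ consists of the sets coded by reals in $\sigma$, we have $H\in L(\sigma)^Z$.

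\begin{definition} For a Q-pair $(R_0,\zeta_0)\in H$, the game $G_H(R_0,\zeta_0)$ is played as follows. Round $n$ begins with a Q-pair $(R_n,\zeta_n)\in H$. Player $\mathbf I$ plays a putative tree $\U_n\in H$ on this pair. Player $\mathbf{II}$ must make one of two moves, and loses if she cannot.
\begin{enumerate}
\item[R-1:] If $\U_n$ has a last model and it is wellfounded, she may \emph{accept}. She then wins.
\item[R-2:] She may play a limit $\lambda\le\lh(\U_n)$ and a cofinal wellfounded branch $c_n\in H$ of $\U_n\res\lambda$, with $c_n\neq[0,\lambda)_{\U_n}$ if $\lambda<\lh(\U_n)$. Then
\[(R_{n+1},\zeta_{n+1})=(Q(c_n,\U_n\res\lambda),\delta(\U_n\res\lambda)).\]
\end{enumerate}
Player $\mathbf{II}$ wins an infinite run if two conditions hold. First, for all large $n$, the branch $c_n$ does not drop in model or degree, $R_{n+1}$ is the whole model of $c_n$, and the degree of the pair stays the same. Second, the resulting direct limit of the $R_n$ is wellfounded.

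A Q-pair in $H$ is \emph{$H$-iterable} if $\mathbf{II}$ has a winning strategy in its game. Let $W$ be the set of Q-pairs in $H$ for which $Z$ satisfies that $\Col(\omega,H)$ forces $\mathbf{II}$ to have a winning strategy.
\end{definition}

Every pair reached in a run that follows a winning strategy for $\mathbf{II}$ is again $H$-iterable.

\begin{lemma}\label{shoenfield}
\begin{enumerate}
\item $W\in L(\sigma)^Z$.
\item Every member of $W$ is $H$-iterable.
\item If $\mathbf{II}$ has a winning strategy for $G_H(R,\zeta)$ that belongs to $Z$, then $(R,\zeta)\in W$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set of legal finite runs is absolute and belongs to $L(\sigma)^Z$. Given a real $z$ coding $H$, this set, and the initial pair, strategies are coded by reals. The statement that a strategy wins for $\mathbf{II}$ is $\Pi^1_1$, so the existence of such a strategy is $\Sigma^1_2(z)$. Its truth does not depend on the choice of $z$.

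Let $g\subseteq\Col(\omega,H)$ be generic over $V$. There is a code $z$ with $L(\sigma)^Z[g]=L[z]^{Z[g]}$. By Shoenfield's theorem in $Z[g]$, this model agrees with $Z[g]$ about the $\Sigma^1_2$ statement. By homogeneity, $W$ is then definable in $L(\sigma)^Z$ from $H$. This proves (1).

A strategy that wins in $Z[g]$ wins in $V[g]$, by $\Pi^1_1$ absoluteness. As $H$ is countable in $V$, Shoenfield's theorem gives a winning strategy in $V$. This proves (2). A strategy in $Z$ that wins in $V$ wins in $V[g]$, and hence in $Z[g]$. This proves (3).
\end{proof}

\section{Comparison and genericity iteration}\label{iterations}

Fix a truth assignment $a$. We describe two rules for choosing extenders. In this section arbitrary cofinal wellfounded branches may be chosen at limit stages.

\smallskip\noindent\textbf{Type A.} We are given a Q-pair $(R,\zeta)$ such that $\zeta>\omega$ and $R$ has an extender above $\zeta$. Then $R|\zeta$ has only finitely many Woodin cardinals. Fix $\mu<\zeta$ above all of them. We form a tree $\T$ on $R|\zeta$, with models $M_\alpha=K_\alpha$, always using the offender in $K_\alpha$ of least index $\ell_\alpha$.

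Since each $\nu(E_\alpha)$ is a cardinal of $K_\alpha$, there are no drops. The same tree can be applied to $R$, at the degree of $(R,\zeta)$. We then write $R_\alpha$ for its models. The image of $R|\zeta$ in $R_\alpha$ is $K_\alpha$.

\smallskip\noindent\textbf{Type B.} We are given incomparable Q-pairs $(R,\zeta)$ and $(R',\zeta)$ with the same base. Put $\mu=\zeta$. We form trees $\T$ and $\U$ on these pairs, with models $M_\alpha$ and $M'_\alpha$ and common indices $\ell_\alpha$. Let $\gamma_\alpha$ be the least index at which $M_\alpha$ and $M'_\alpha$ disagree, and let $K_\alpha=M_\alpha\|\gamma_\alpha$. If $K_\alpha$ has an offender, then $\ell_\alpha$ is the least index of one, and $\alpha$ is a \emph{genericity stage}. Otherwise $\ell_\alpha=\gamma_\alpha$. In type A all stages count as genericity stages.

\begin{lemma}\label{normal} The indices $\ell_\alpha$ increase. For limit $\lambda$, the model $M(\T\res\lambda)$ has no offenders.
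\end{lemma}
\begin{proof}
Let $\beta<\alpha$. By coherence, the models at stage $\alpha$ agree with $K_\beta$ below $\ell_\beta$ and are passive at $\ell_\beta$. So for both assertions it suffices to show that $K_\beta\|\ell_\beta$ has no offenders. This is clear unless $\beta$ is a genericity stage.

In that case $\nu(E_\beta)$ is the largest cardinal of $K_\beta\|\ell_\beta$, and it is a cardinal of $K_\beta$. By acceptability, every cardinal of $K_\beta\|\ell_\beta$ is a cardinal of $K_\beta$. An offender in $K_\beta\|\ell_\beta$ would thus be an offender in $K_\beta$ of index less than $\ell_\beta$.
\end{proof}

\begin{lemma}\label{incomparable} In type B, the models $M_\alpha$ and $M'_\alpha$ are never comparable.
\end{lemma}
\begin{proof}
Let $\alpha>0$ be the least counterexample, say with $M_\alpha\ins M'_\alpha$.

Suppose first that $\T$ uses no extender before $\alpha$. Then $M_\alpha=R$, and $\U$ used an extender of index $\ell_0\in(\zeta,o(R)]$. By Fact~\ref{cores}, $R\neq M'_\alpha$, so $R\pins M'_\alpha$. But $J(R)$ collapses $\ell_0$, which is a cardinal of $M'_\alpha$.

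So $\T$ uses an extender, and $M_\alpha$ is unsound over $R|\zeta$. Hence $M_\alpha=M'_\alpha$, and $\U$ also uses an extender. Let $C$ be the common core, and let $\varepsilon$ and $\varepsilon'$ be given by Fact~\ref{cores} for $\T$ and $\U$. If $\varepsilon<\varepsilon'$, then $C$ is active at $\ell_\varepsilon$, whereas $M'_{\varepsilon'}$ is passive there. This contradicts $C\ins M'_{\varepsilon'}$. By symmetry, $\varepsilon=\varepsilon'$.

Now $C$ is an initial segment of both $M_\varepsilon$ and $M'_\varepsilon$. So $C\pins K_\varepsilon$ and $\ell_\varepsilon\le o(C)<\gamma_\varepsilon$. Thus $\varepsilon$ is a genericity stage, and $\nu(E_\varepsilon)$ is a cardinal of $K_\varepsilon$. This is impossible, since $C$ projects below $\nu(E_\varepsilon)$.
\end{proof}

\begin{lemma}\label{termination} Let $Y$ be an inner model of $\ZFC$ in which $M_0$ (and $M'_0$, in type B) is countable. Let $\xi=\omega_1^Y$, and suppose $a\res\xi\in Y$. Then $Y$ does not contain an iteration of type A or B of length $\xi+1$ with these starting models.
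\end{lemma}
\begin{proof}
Suppose it does, and work in $Y$. Let $\pi$ be an elementary embedding of a countable transitive set into a large rank, with the trees and $a\res\xi$ in its range. Let $\kappa=\crit(\pi)$. As in the proof of the comparison lemma \cite[\S3.2]{Outline}, $\kappa$ lies on the branch $[0,\xi]_\T$, the branch does not drop after $\kappa$, and $i^\T_{\kappa\xi}=\pi\res M_\kappa$. So the first extender $E$ used on this branch after $\kappa$ is an initial segment of the extender derived from $\pi$.

In type B the same holds for the corresponding extender of $\U$. By the initial segment condition, the two extenders are equal and were used at the same stage. That stage must be a genericity stage.

In either type, then, $E$ was chosen as an offender. Let $\vec\varphi$ and $j$ give an axiom of $E$ that $a$ falsifies. Since $\pi(\vec\varphi)_j=i_E(\vec\varphi)_j$, the assignment $a\res\xi$ satisfies a member of $\pi(\vec\varphi)$. By elementarity, $a\res\kappa$ satisfies a member of $\vec\varphi$. So the axiom is true, a contradiction.
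\end{proof}

\section{The countable part of an $\omega$-small mouse}\label{core}

Throughout this section $\M$ is an $\omega$-small mouse, $\sigma=\R\cap\M$, and $\m=\M|\omega_1^\M$. Let $H$ be the universe of $\m$ and $\theta=o(\m)$. Let $Z$ be a transitive model of $\ZFC^-$ with $\m\in Z$. We assume
\begin{equation}\m\notin L(\sigma)^Z.\tag{$*$}\end{equation}

\begin{lemma}\label{closure} The active levels and the projecting levels are both cofinal in $\m$, and $H=\bigcup_{y\in\sigma}\HC^{L[y]}$. The projecting levels above any given one have order type $\theta$.
\end{lemma}
\begin{proof}
Each proper level of $\m$ is coded by a real in $\sigma$, and so belongs to $L(\sigma)^Z$. If the active levels were bounded, $\m$ would be a level of the $J$-hierarchy over a member of $L(\sigma)^Z$, contrary to $(*)$. The projecting levels are cofinal because every set is countable in $\m$.

If $N$ is projecting, then $\HC^{L[N]}\subseteq H$ by Fact~\ref{sharps}. This gives the description of $H$. Also, $\omega_1^{L[N]}$ many levels of $L[N]$ above $N$ are projecting levels of $\m$, and $\omega_1^{L[N]}>o(N)$. This gives the order type.
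\end{proof}

So section~\ref{games} applies to $H$ and $Z$. Let $W$ be as defined there.

\begin{theorem}[$\ZF+\DC$]\label{recognition} Assume $(*)$, and let $N$ be a projecting level of $\m$. Then $(N,\omega)\in W$, and $N$ is comparable with $N'$ whenever $(N',\omega)$ is $H$-iterable.
\end{theorem}

The proof takes up the rest of this section.

\subsection{A minimal counterexample}
Fix $N$, and fix a strategy $\Gamma$ for $N$ as in Fact~\ref{stacks}. We define \emph{nodes}. Each node is a finite stack by $\Gamma$ together with a Q-pair, and we usually name a node by its pair.

The root is $(N,\omega)$, with the empty stack. To get a \emph{child} of a node $(R,\zeta)$, first play one more countable round by $\Gamma$, on $R$ at the degree of $(R,\zeta)$. The round need not be above $\zeta$. Let $S$ be its last model. Then choose a Q-pair $(R^*,\zeta^*)$ with $R^*\ins S$ and $\zeta^*>\omega$; if $R^*=S$, its degree must not exceed the last degree of the round. The child is \emph{strict} if $R^*\ne S$. The pair of every node is iterable.

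\begin{definition} A node $(R,\zeta)$ is \emph{settled} if either $R|\zeta\notin H$, or both of the following hold:
\begin{enumerate}
\item $(R,\zeta)\in W$;
\item $R$ is comparable with $R'$ for every $H$-iterable $(R',\zeta)$ with base $R|\zeta$.
\end{enumerate}
\end{definition}

We must show that the root is settled. Suppose it is not. An infinite chain of children contains only finitely many strict ones, by Fact~\ref{stacks}. So by $\DC$ there is an unsettled node $s$ with the following property, where $\D$ consists of $s$ and all its descendants:
\begin{equation}\text{every strict child of a member of $\D$ is settled.}\tag{$**$}\end{equation}
We shall prove that $s$ is settled.

\subsection{Iterating to make $\m$ generic}
Let $(R,\zeta)\in\D$. Suppose that it is an input of type A with $R|\zeta\in H$, or that it forms an input of type B together with $(R',\zeta)$, where $R,R'\in H$.

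Choose a projecting level $N_0\pins\m$ containing $R|\zeta$ in type A, and containing $R$ and $R'$ in type B. Let $\langle N_\xi:\xi<\theta\rangle$ list, in increasing order, the projecting levels of $\m$ from $N_0$ on. Let $x_\xi$ be the least subset of $\omega$ in $J(N_\xi)$ that codes $N_\xi$. Put
\[a=\{(\xi,n):\xi<\theta\text{ and }n\in x_\xi\},\qquad B_\eta=\bigcup_{\xi<\eta}N_\xi\quad(\eta\text{ a limit}).\]
Then $L[a\res\eta]=L[B_\eta]$. The starting models, and all ordinals below $\eta$, are countable in this model.

Run the iteration of section~\ref{iterations} for this $a$. At a limit stage $\lambda$ let $\Gamma$ choose the branch $b$ of $\T\res\lambda$, and put
\[\delta_\lambda=\delta(\T\res\lambda),\qquad Q_\lambda=Q(b,\T\res\lambda).\]
Call $\lambda$ \emph{short} if $Q_\lambda\ne M_\lambda$. In that case $(Q_\lambda,\delta_\lambda)$ is terminal and is a strict child of $(R,\zeta)$. At a short stage in type B, extend $\U$ by the cofinal wellfounded branch $c$ with $Q_\lambda\pins M'_c$. There is at most one such branch, by Fact~\ref{branches}. We stop as soon as one of the following occurs.
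\begin{enumerate}
\item[S-1:] A limit stage $\lambda$ with $\delta_\lambda<\theta$ is not short.
\item[S-2:] In type B, a limit stage $\lambda$ with $\delta_\lambda<\theta$ is short, but there is no such branch $c$.
\item[S-3:] In type B, an ultrapower in $\U$ is illfounded.
\item[S-4:] In type A, $K_\alpha$ has no offender, and S-1 does not apply.
\item[S-5:] At a limit stage, $\delta_\lambda\ge\theta$. This case takes precedence over S-4.
\end{enumerate}

The next lemma shows that the iteration can be computed from $\m$, without $\Gamma$. Statements about $\T$ are meant to include $\U$ in type B.

\begin{lemma}\label{local}
\begin{enumerate}
\item Let $\eta<\theta$ be a limit ordinal, and let $\alpha$ be a stage with $\ell_\beta<\eta$ for all $\beta<\alpha$. Then $\T\res\alpha\in L[a\res\eta]$. If also $\sup_{\beta<\alpha}\ell_\beta<\eta$, and neither S-1 nor S-2 occurs at $\alpha$, then $\T\res(\alpha+1)\in L[a\res\eta]$. These trees are computed from $a\res\eta$, $\mu$ and the starting models by a single absolute recursion.
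\item Let $\lambda$ be a limit stage with $\delta=\delta_\lambda<\theta$, and let $K=M(\T\res\lambda)$. Let $(Q,\delta)$ be an iterable Q-pair with base $K$, where $Q$ has an extender above $\delta$. Then $\delta=o(B_\delta)=\omega_1^{N_\delta}$, and $Q$ is a model of the P-construction of $N_\delta$ over $K$, the generic being given by $a\res\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove both parts by induction on the stages.

For (1), if $\ell_\beta<\eta$, then $\ell_\beta$ is determined by $a\res\eta$ and the models at stage $\beta$. Consider a limit stage $\lambda$ that the iteration passes, with $\delta_\lambda<\eta$, and let $K=M(\T\res\lambda)$. If $Q_\lambda$ has no extender above $\delta_\lambda$, it is the first level of the $J$-hierarchy over $K$ that forms a terminal pair with $\delta_\lambda$. Otherwise there is no such level, by Fact~\ref{sharps}. Then (2) applies, and $Q_\lambda$, being terminal, is the last model of the P-construction of $N_{\delta_\lambda}$ over $K$. The level $N_{\delta_\lambda}$ is coded into $a\res\eta$. In either case we have computed $Q_\lambda$, and Fact~\ref{branches} gives the branches.

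For (2), part (1) gives $\T\res\lambda\in L[a\res\delta]$; this uses (2) only at earlier stages. By Fact~\ref{sharps}, $\delta$ is Woodin in $L[K]$. By Lemma~\ref{normal} and Fact~\ref{algebra}, $a\res\delta$ determines a filter $G$ that is generic over $L[K]$ and over $Q$. So $\delta$ is regular in $L[K][G]=L[a\res\delta]$. Each $N_\xi$ with $\xi<\delta$ is countable there. It follows that
\[\delta=\omega_1^{L[a\res\delta]}=o(B_\delta).\]
By condensation, the universe of $B_\delta$ is $\HC^{L[a\res\delta]}$. Since $N_\delta$ is the first projecting level extending $B_\delta$, we also have $\delta=\omega_1^{N_\delta}<o(N_\delta)$.

The proper initial segments of $\T\res\lambda$ are countable in $L[a\res\delta]$, so they belong to $B_\delta$, and the recursion in (1) can be carried out there. Thus $K$ is definable from parameters over $B_\delta$, as is $G$. Conversely, $B_\delta$ has universe $L_\delta[a\res\delta]$, and its extender sequence is read off from $a\res\delta$. So $J(K)[G]$ and $J(B_\delta)$ have the same universe. As $Q$ is $\omega$-small and has an extender above $\delta$, the premouse $K$ has finitely many Woodin cardinals. Hence Fact~\ref{Pcon} applies.

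Let $P$ be the last model of the P-construction. By Fact~\ref{compare}, $P$ and $Q$ are comparable. Suppose $P\pins Q$. Then $\delta$ is Woodin in the premouse $J(P)$, so the construction can only have stopped because $o(P)=o(N_\delta)$. Then $N_\delta\in Q[G]$, and $Q[G]$ contains a map of $\omega$ onto $\delta$. This contradicts Fact~\ref{algebra}. So $Q\ins P$.
\end{proof}

By Lemmas~\ref{closure} and \ref{local}(1), and induction, every $\ell_\alpha$ is less than $\theta$. If the iteration stops by S-1 or S-2 at $\lambda$, then the trees of length $\lambda$ are in $H$. If it stops by S-3, then the putative tree $\U$ is in $H$.

The following lemma is the central step.

\begin{lemma}\label{stops} The iteration stops by S-1, S-2 or S-3.
\end{lemma}
\begin{proof}
Suppose S-4 occurs at $\alpha$, and let $\eta=o(K_\alpha)$. Then $\sup_{\beta<\alpha}\ell_\beta<\eta<\theta$. The iterable model $R_\alpha$ has an extender above its Woodin cardinal $\eta$. By Facts~\ref{sharps} and \ref{algebra}, $\eta$ is regular and uncountable in $L[K_\alpha][a\res\eta]$. But $K_\alpha$ is countable in $L[a\res\eta]$, by Lemma~\ref{local}(1). So S-4 does not occur.

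Suppose S-5 occurs. We show how to compute $N_\xi$ from $\langle N_\beta:\beta<\xi\rangle$, uniformly for $0<\xi<\theta$. The parameters will be $H$, $W$, $\mu$ and the starting models.

At successors, $N_{\xi+1}=J(N_\xi)$. Let $\xi$ be a limit. If $N_\xi$ has no extender above $o(B_\xi)$, then it is the first level of the $J$-hierarchy over $B_\xi$ that projects to $\omega$, counting $B_\xi$ itself as a level.

Assume instead that $N_\xi$ has an extender above $o(B_\xi)$. Then $o(B_\xi)=\omega_1^{N_\xi}$. By Fact~\ref{sharps}, all reals of $L[B_\xi]$ are in $B_\xi$. So no level over $B_\xi$ projects to $\omega$, and we can tell the two cases apart inside $H$. Moreover $o(B_\xi)=\omega_1^{L[a\res\xi]}$. The increasing sequence $\langle o(N_\beta):\beta<\xi\rangle$ is cofinal in this ordinal and belongs to $L[a\res\xi]$. Therefore
\[\xi=o(B_\xi)=\omega_1^{L[a\res\xi]}.\]
By Lemma~\ref{local}(1) and induction, the models at each stage $\alpha<\xi$ are countable in $L[a\res\xi]$, so $\ell_\alpha<\xi$. Thus stage $\xi$ is reached, $\delta_\xi=\xi$, and we can compute $\T\res\xi$ and $K=M(\T\res\xi)$ from $a\res\xi$. Since $\xi<\theta$, the iteration passes this stage. In particular the stage is short.

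Let $Q=Q_\xi$. The node $(Q,\xi)$ is settled by $(**)$, and its base $K$ is in $H$. So $(Q,\xi)\in W$, and it is comparable with every pair in $W$ with base $K$. Comparable terminal pairs with the same base are equal. Hence
\begin{equation*}(Q,\xi)\text{ is the only terminal pair in $W$ with base $K$.}\end{equation*}
This computes $Q$.

If $Q$ had no extender above $\xi$, it would belong to $L[a\res\xi]$. By Fact~\ref{branches}, so would the branches chosen at stage $\xi$, contrary to Lemma~\ref{termination}. So Lemma~\ref{local}(2) applies. Let $S=N_\xi|o(Q)$. By Fact~\ref{Pcon}(1), we can compute $S$ from $Q$ and $a\res\xi$.

We claim that $N_\xi$ has no extender above $o(S)$. Suppose it has one. Since $Q$ is sound, projects to an ordinal $\le\xi$, and is definable over $S$, the ordinal $o(S)$ has cardinality $\xi$ in $J(S)$. The critical point of the first extender above $o(S)$ is a cardinal greater than $\xi$ in the level where that extender is active. So this critical point exceeds $o(S)$. Fact~\ref{sharps} now gives $\xi=\omega_1^{L[S]}$. But $L[S]$ contains $a\res\xi$, the trees of length $\xi$, and $Q$. It therefore contains the branches chosen at stage $\xi$. This again contradicts Lemma~\ref{termination}, and the claim follows.

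So $N_\xi$ is the first level of the $J$-hierarchy over $S$ that projects to $\omega$, counting $S$ itself. This completes the computation of $N_\xi$.

Each step involves only members of $H$, and is absolute to transitive models of $\ZF^-$ containing $H$ and $W$. By Lemma~\ref{shoenfield}(1), the recursion can be carried out in $L(\sigma)^Z$, starting from $N_0$. Thus $\m=\bigcup_{\xi<\theta}N_\xi\in L(\sigma)^Z$, contrary to $(*)$.
\end{proof}

\subsection{The node $s$ belongs to $W$}

\begin{definition} A Q-pair $(R,\zeta)\in H$ of degree $k$, with $\zeta>\omega$, is \emph{certified} if one of the following holds:
\begin{enumerate}
\item $R$ has no extender above $\zeta$;
\item there is a Q-pair $(P,\delta)$ of degree $k$, where $P$ is a model of the P-construction over $P|\delta$ of some projecting level of $\m$, and there is a near $k$-embedding $R\to P$ sending $\zeta$ to $\delta$.
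\end{enumerate}
\end{definition}

Certified pairs are iterable, by Facts~\ref{compare} and \ref{Pcon}. The existence of an embedding between countable structures is $\Sigma^1_1$, so the set of certified pairs belongs to $Z$.

\begin{lemma}\label{present} If $(R,\zeta)\in\D$, $\zeta>\omega$ and $R|\zeta\in H$, then $R\in H$ and $(R,\zeta)$ is certified.
\end{lemma}
\begin{proof}
If $R$ has no extender above $\zeta$, then $R$ belongs to $L[R|\zeta]$ and has cardinality at most $\zeta$ there. So $R\in H$ by Lemma~\ref{closure}, and we are done.

Otherwise run the iteration of type A. By Lemma~\ref{stops} it stops by S-1, at some stage $\lambda$. Since $K_\lambda$ has no Woodin cardinal above $\mu$, this means that $\delta=\delta_\lambda$ equals $o(K_\lambda)$. So the iteration map $i\colon R\to R_\lambda$ sends $\zeta$ to $\delta$.

Let $k$ be the degree of $(R,\zeta)$. The generators of $i$ lie below $\delta$, so $R_\lambda$ is the $r\Sigma_{k+1}$-hull of $\delta$ together with the image of the standard parameter of $R$ over $R|\zeta$. Solidity is preserved by $i$. Hence $(R_\lambda,\delta)$ is a Q-pair of degree $k$, and it is iterable by $\Gamma$. By Lemma~\ref{local}(2), $R_\lambda$ is a model of a P-construction of $N_\delta$. In particular $R_\lambda\in H$, and $o(R)\le o(R_\lambda)<\theta$.

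Choose $y\in\sigma$ coding $R|\zeta$, $R_\lambda$ and the ordinal $o(R)$. Consider the statement that there is a Q-pair $(\tilde R,\zeta)$ of degree $k$, with base $R|\zeta$ and height $o(R)$, and a near $k$-embedding $\tilde R\to R_\lambda$ sending $\zeta$ to $\delta$. This statement is $\Sigma^1_1(y)$ and true, so it has a witness $\tilde R\in\HC^{L[y]}\subseteq H$. By Fact~\ref{compare}, $(\tilde R,\zeta)$ is iterable and $\tilde R$ is comparable with $R$. They have the same height, so $R=\tilde R\in H$. The map $i$ shows that $(R,\zeta)$ is certified.
\end{proof}

Since $s$ is unsettled, its base is in $H$. So its pair is in $H$, either by Lemma~\ref{present} or because $s$ is the root.

\begin{lemma}\label{inW} The pair of $s$ belongs to $W$.
\end{lemma}
\begin{proof}
Player $\mathbf{II}$ uses the following strategy. Given $\U$, she looks for the least $\lambda$ at which she has a move of kind R-2 leading to a certified pair. If there is one, she makes that move. The branch is unique by Facts~\ref{compare} and \ref{branches}. If there is none, she accepts. This strategy belongs to $Z$. By Lemma~\ref{shoenfield}(3), it is enough to show that it wins.

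Suppose the current pair is that of a node in $\D$, and let $\U\in H$ be the move of $\mathbf I$. Let $\lambda\le\lh(\U)$ be a limit such that $\U\res\lambda$ is by $\Gamma$, and let $b$ be the branch that $\Gamma$ chooses for it. Then $(Q(b,\U\res\lambda),\delta(\U\res\lambda))$ is a node in $\D$ with base in $H$. It is certified by Lemma~\ref{present}, and $b\in H$ by Fact~\ref{branches}. No other branch of $\U\res\lambda$ leads to a certified pair.

It follows that $\mathbf{II}$ plays the branch of $\Gamma$ at the first limit where $\U$ departs from $\Gamma$ or ends. If there is no such limit, then $\U$ is by $\Gamma$ and has a wellfounded last model, and she accepts. So she always moves legally, and the play stays in $\D$. An infinite run is a stack by $\Gamma$, and she wins it by Fact~\ref{stacks}.
\end{proof}

\subsection{The node $s$ has no rival}

\begin{lemma}\label{rival} Let $(R_0,\zeta_0)$ be the pair of $s$. Then $R_0$ is comparable with $R'_0$ whenever $(R'_0,\zeta_0)$ is $H$-iterable and has the same base.
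\end{lemma}
\begin{proof}
Suppose not, and let $\tau$ be a winning strategy for $\mathbf{II}$ in $G_H(R'_0,\zeta_0)$. We construct nodes $(R_n,\zeta_n)\in\D$, each a child of the one before, and a run by $\tau$ with pairs $(R'_n,\zeta_n)$. We maintain that $R_n$ and $R'_n$ belong to $H$, agree up to $\zeta_n$, and are incomparable.

Given stage $n$, run the iteration of type B on $R_n$ and $R'_n$. By Lemma~\ref{stops} it produces a putative tree $\U\in H$ on $R'_n$, which has limit length or an illfounded last model. Let $\mathbf I$ play $\U$. Then $\tau$ cannot accept, so it plays some $\lambda$ and $c$. Let $Q'=Q(c,\U\res\lambda)$. The pair $(Q',\delta_\lambda)$ is $H$-iterable and has the same base as $(Q_\lambda,\delta_\lambda)$. Lemma~\ref{incomparable} allows any choice of wellfounded branches, so
\begin{equation}\label{apart} M_\lambda\text{ and }M'_c\text{ are incomparable.}\end{equation}

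Suppose $\lambda$ is short. By $(**)$, the node $(Q_\lambda,\delta_\lambda)$ is settled, so $Q_\lambda$ and $Q'$ are comparable. Since $Q_\lambda$ is terminal, $Q'\ins Q_\lambda\pins M_\lambda$. By \eqref{apart}, $Q'\neq M'_c$. So $Q'$ is terminal too, and $Q_\lambda=Q'\pins M'_c$. But then our iteration passed stage $\lambda$ and chose the branch $c$ there. So $\tau$ has violated R-2, a contradiction.

Thus $\lambda$ is not short, and $Q_\lambda=M_\lambda$. By \eqref{apart} we do not have $Q_\lambda\ins Q'$. If $Q'\pins Q_\lambda$, then $Q'\neq M'_c$ by \eqref{apart}, so $Q'$ is terminal, which is impossible. So $Q_\lambda$ and $Q'$ are incomparable. Put
\[R_{n+1}=Q_\lambda,\qquad R'_{n+1}=Q',\qquad \zeta_{n+1}=\delta_\lambda.\]
By Lemma~\ref{present}, $R_{n+1}\in H$. This completes the construction.

Both $\Gamma$ and $\tau$ are winning. So we can fix $n\ge1$ beyond which neither side drops in model or degree, and the direct limits $R_\infty$ and $R'_\infty$ are wellfounded. For $j\ge n$, the maps from $R_j$ and $R'_j$ into the limits are the identity on $\zeta_j+1$. Hence the limits agree up to $\zeta_j$, and $\zeta_j$ is Woodin in both.

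Let $\zeta_\infty=\sup_j\zeta_j$. An extender of either limit with index $\ge\zeta_\infty$ would have its critical point above all these Woodin cardinals, contrary to $\omega$-smallness. So both limits are levels of the $J$-hierarchy over their common initial segment of height $\zeta_\infty$, and they are comparable.

By Fact~\ref{cores}, both limits project to an ordinal $\le\zeta_n$. If one were a proper initial segment of the other, then $\zeta_{n+1}$ would not be a cardinal in the longer one. So $R_\infty=R'_\infty$. Taking cores over $R_n|\zeta_n$, Fact~\ref{cores} gives $R_n=R'_n$. This is a contradiction.
\end{proof}

Lemmas~\ref{inW} and \ref{rival} show that $s$ is settled, contrary to its choice. The proof of Theorem~\ref{recognition} is complete.\qed

\begin{rmk} At the end of Lemma~\ref{rival}, $\omega$-smallness makes the limit models comparable as soon as they are wellfounded. This is why a $\Pi^1_1$ payoff suffices, and hence why the argument takes place in $L(\sigma)$.
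\end{rmk}

\section{Mice and wellorders}\label{final}

\begin{theorem}[$\ZF+\DC$]\label{main} Let $\M$ be an $\omega$-small mouse, possibly over a real. Put $\sigma=\R\cap\M$ and $\m=\M|\omega_1^\M$. Then $L(\sigma)=L[\m]$. Moreover, $\m\in L(\sigma)^Z$ for every transitive model $Z$ of $\ZFC^-$ with $\m\in Z$.
\end{theorem}
\begin{proof}
Suppose $\m\notin L(\sigma)^Z$, and adopt the notation of section~\ref{core}. By Theorem~\ref{recognition}, $(N,\omega)\in W$ for every projecting level $N$ of $\m$. Conversely, let $(N',\omega)\in W$. Since $N'\in H$, some projecting level $N$ of $\m$ is taller than $N'$. By Lemma~\ref{shoenfield}(2) and Theorem~\ref{recognition}, $N'\pins N$. Therefore
\[\m=\bigcup\{N:(N,\omega)\in W\}.\]
By Lemma~\ref{shoenfield}(1), $\m\in L(\sigma)^Z$ after all.

Taking $Z=L[\m]$ gives $\m\in L(\sigma)$. Since $\sigma\in L[\m]$, the two models are equal.
\end{proof}

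In particular, the order of construction of the reals of $\M$ belongs to $L(\sigma)$. This is Steel's conjecture. The second assertion of the theorem shows that a mouse satisfying enough set theory sees this for itself.

\begin{corollary}[$\ZF+\DC$] Let $\M$ be an $\omega$-small premouse, of any height, satisfying $\ZFC^-+{}$``$\omega_1$ exists''. Suppose every countable premouse that embeds elementarily into an initial segment of $\M$ is a mouse. Then $\M$ satisfies that $\R$ has a wellorder in $L(\R)$.
\end{corollary}
\begin{proof}
If $\M$ is a proper class, replace it by $\M|\omega_2^\M$. By passing to a countable elementary substructure, we may assume that $\M$ is a mouse. Now apply Theorem~\ref{main} with $Z$ the universe of $\M$.
\end{proof}

Steel's other conjecture in \cite{TWMS} concerns inner model operators; see \cite{Rud} for this notion and \cite[Conjecture 1.8]{Gaps} for the statement.

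\begin{corollary}[$\ZF+\DC+\AD^{L(\R)}$]\label{operators} Let $\mathsf M$ be an inner model operator in $L(\R)$. Then for a cone of reals $x$, the set $\mathsf M(x)$ has a wellorder in $L(\mathsf M(x))$.
\end{corollary}
\begin{proof}
Steel \cite{TWMS} showed that this statement follows from his conjecture on $\omega$-small mice, relativized to an arbitrary real (see also \cite[\S1.4]{Gaps}). Theorem~\ref{main} proves the relativized conjecture, both in $V$ and in $L(\R)$.
\end{proof}

Finally we answer Question (Q). The part of the argument dealing with reals closed under $y\mapsto M_\omega^\#(y)$ is folklore. Here $M_\omega^\#(y)$ is the least sound mouse over $y$ that is not $\omega$-small. We use the following form of Woodin's theorems on genericity iterations and derived models.

\begin{fact}[$\ZFC$; Woodin, see {\cite[\S7.2]{Outline}} and \cite{DMT}]\label{woodin} Suppose $M_\omega^\#(y)$ exists. Then $\R^\#$ exists and $L(\R)\models\AD$. For each formula $\varphi$ there is a $\Sigma_1$ formula $\psi$, in the language of premice, with the following property. Let $P$ be a countable nondropping iterate of $M_\omega^\#(y)$ with least Woodin cardinal $\delta$, let $g\subseteq\Col(\omega,\delta)$ be $P$-generic, and let $w\in\R\cap P[g]$. Then
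\[L(\R)\models\varphi(y,w,\vec c)\quad\Longleftrightarrow\quad P[g]\models\psi(y,w),\]
where $\vec c$ is an increasing tuple of indiscernibles for $L(\R)$. Every real $w$ belongs to some such $P[g]$.
\end{fact}

\begin{theorem}[$\ZFC$]\label{dichotomy} Let $\M$ be any mouse and $\sigma=\R\cap\M$. Either $L(\sigma)=L[\M|\omega_1^\M]$, and so $L(\sigma)\models\AC$, or $L(\sigma)\models\AD$ and $L(\sigma)$ embeds elementarily into $L(\R)$.
\end{theorem}
\begin{proof}
Let $\m=\M|\omega_1^\M$, and suppose $\m\notin L(\sigma)$. As in Lemma~\ref{closure}, the active levels and the projecting levels are cofinal in $\m$. Let $y$ be the canonical real code of a projecting level. In the usual way, $\m$ can be reorganized as a mouse $\m^y$ over $y$, with the same reals and with $L[\m^y]=L[\m]$. By Theorem~\ref{main}, $\m^y$ is not $\omega$-small. So $M_\omega^\#(y)\in\m$. The reals $y$ of this kind are Turing cofinal in $\sigma$.

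Suppose $L(\R)\models\exists w\in\R\,\varphi(y,w,\vec c)$, for such a $y$ and indiscernibles $\vec c$. By Fact~\ref{woodin}, some condition forces $\exists w\in\R\,\psi(y,w)$ over an iterate of $M_\omega^\#(y)$. By elementarity, some condition forces it over $M_\omega^\#(y)$ itself. This mouse is countable in $\m$, so $\m$ contains a generic through that condition. By Fact~\ref{woodin} again, there is a witness $w\in\sigma$.

Let $X$ be the class of sets definable in $L(\R)$ from members of $\sigma$ and indiscernibles. By the last paragraph, every nonempty set of reals in $X$ meets $\sigma$. So $X\cap\R=\sigma$. Since each element of $L(\R)$ is ordinal definable there from a real, it also follows that $X\prec L(\R)$. The transitive collapse of $X$ is $L(\sigma)$. The inverse of the collapse is the required embedding, and $L(\sigma)\models\AD$ by Fact~\ref{woodin}.
\end{proof}

\end{document}
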